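\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\eps}{\varepsilon}

\title{Optimal approximation of stable matchings with ties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm for maximum stable matching whose approximation ratio equals the integrality gap of the natural linear program, for every pair of bounds on the lengths of the ties of men and of women. If the ties of just one side have length at most $a$, the ratio is $\frac32-\frac1{4a}$ for $a\ge3$ and $1+\frac{1}{4-2\ln 2}$ for $a=2$. Only $\frac32$ was known in these cases. At an additional loss of $\eps$ the algorithm runs in nearly linear time. Under the Unique Games Conjecture the ratio is optimal for every pair of bounds. In particular, $\frac32$ is optimal for arbitrary ties and $1+\frac1e$ is optimal for one-sided ties.
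\end{abstract}

\section{Introduction}

An instance of {\bf Stable Matchings} is a simple bipartite graph $G=(U\cup W,E)$ on men $U$ and women $W$, in which every person $v$ ranks the set $E(v)$ of incident edges. We write $e\succeq_v f$ if $e$ is at least as good for $v$ as $f$, and $e\succ_v f$ if it is strictly better. A maximal set of edges that are equally good for $v$ is a {\bf tie}, and its size is its {\bf length}. Any edge is better than being single. An edge {\bf blocks} a matching $M$ if both its ends strictly prefer it to their situation in $M$, and $M$ is {\bf stable} if no edge blocks it. We look for a stable matching of the largest size, denoted $\opt(G)$. The numbers of people and of edges are $n$ and $m$. For $a,b\in\{1,2,\dots,\infty\}$, an {\bf $(a,b)$-instance} is one in which the ties of men have length at most $a$ and the ties of women have length at most $b$.

For $x\in\mathbb R_{\ge0}^E$ and $F\subseteq E$ let $x(F)=\sum_{e\in F}x_e$ be the {\bf mass} of $F$, and let $|x|=x(E)$. For $e\in E(v)$ put
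\[
\beta_v(e)=1-\sum_{f\succeq_v e}x_f,\qquad \gamma_v(e)=1-\sum_{f\succ_v e}x_f .
\]
Thus the ties of $v$, from the best to the worst, occupy consecutive intervals $(\beta,\gamma]$ going down from $1$. We call $x$ {\bf feasible} if
\begin{equation}\label{LP}
x(E(v))\le1\ \text{ for all } v,\qquad \beta_u(e)+\beta_w(e)+x_e\le 1\ \text{ for all } e=(u,w).
\end{equation}
This is the usual relaxation \cite{IMY}, and its integral points are the stable matchings. Let $\lp(G)$ be the largest value $|x|$ of a feasible $x$. The {\bf integrality gap} $\rho(a,b)$ is the supremum of $\lp(G)/\opt(G)$ over $(a,b)$-instances with at least one edge. It is at most $2$, because stable matchings are maximal.

\medskip\noindent{\bf Previous results}
A stable matching can be found in linear time \cite{GS}, but finding a largest one is NP-hard \cite{Manlove}. McDermid \cite{McD} obtained the ratio $\frac32$, and Paluch \cite{Paluch} and Kir\'aly \cite{Kir2} obtained it in linear time. Better ratios are known in two cases. For $(1,b)$-instances Lam and Plaxton \cite{LP1,LP2} achieved $1+(1-\frac1b)^b$, which tends to $1+\frac1e$. For $(a,a)$-instances Koenemann, Pashkovich and Tofigzade \cite{KPT} achieved $\frac{3a-2}{2a-1}=\frac32-\frac1{4a-2}$, extending the case $a=2$ of \cite{CP}. Both numbers match lower bounds on the integrality gap from \cite{IMY}.

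The Unique Games Conjecture (UGC) \cite{Khot} was known to exclude ratios below $\frac43$ for $(2,2)$-instances \cite{Y} and below $\frac54$ for $(1,2)$-instances \cite{HIMY07}. As far as we know, no better bound for longer ties has been derived from it. Dudycz, Manurangsi and Marcinkowski \cite{DMM}, using a connection with minimum maximal matchings \cite{HIMY15}, excluded ratios below $\frac32$ for arbitrary ties under either of two stronger variants of the UGC. A proof of the UGC itself was announced in a recent preprint \cite{OAI}.

\medskip\noindent{\bf Our results}
We show that $\rho(a,b)$ is the approximation threshold for all $a$ and $b$. A single polynomial-time algorithm has ratio $\rho(a,b)$ on $(a,b)$-instances (Theorem~\ref{T:alg}). Under the UGC it is NP-hard to achieve any smaller constant (Theorem~\ref{T:hard}). The ratio $\rho(a,b)+\eps$ can be achieved in time $m\cdot\mathrm{poly}(\log m,1/\eps)$ (Theorem~\ref{T:fast}). The values of $\rho$ are as follows (Theorem~\ref{T:val}).

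\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|l|l|c}
tie lengths & threshold $\rho$ & previous ratio & previous UGC bound\\ \hline
$(\infty,\infty)$ & $\frac32$ & the same & $\frac43$\\
$(a,b)$, $3\le a<b\le\infty$ & $\frac32-\frac1{4a}$ & $\frac32-\frac1{4b-2}$ & $\frac43$\\
$(a,a)$, $a\ge2$ & $\frac32-\frac1{4a-2}$ & the same & $\frac43$\\
$(2,\infty)$ & $1+\frac1{4-2\ln2}\approx1.3826$ & $\frac32$ & $\frac43$\\
$(1,b)$, $b\ge2$ & $1+(1-\frac1b)^b$ & the same & $\frac54$
\end{tabular}
\end{center}

For the remaining pairs $(2,b)$ with $3\le b<\infty$ the algorithm is optimal as well, but we have no closed form for its ratio. It lies between $1.375$ and $1.3827$.

The UGC is used only in Theorem~\ref{T:hard}. Given the result of \cite{OAI}, which we have not verified, that theorem needs no assumption. It then shows that the ratio $\frac32$ of \cite{McD,Paluch,Kir2} cannot be improved unless $\mathrm P=\mathrm{NP}$, and the same follows for the many-to-many algorithm of \cite{Paluch}.

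Our algorithm returns a matching together with a certificate. The main step turns any such certificate into a family of hard instances with the same tie lengths. So whenever the algorithm does badly against the linear program, every efficient algorithm does equally badly somewhere.

Several ingredients come from earlier work. Priorities for breaking ties go back to Kir\'aly \cite{Kir1}, and priorities guided by the linear program to \cite{IMY,LP1}. Our rule is a symmetric, two-sided relative of the one in \cite{LP1}. Running the Gale--Shapley algorithm on parallel copies of the edges follows Yokoi \cite{Yokoi} (see also \cite{Csaji}), and using many levels to force a nearly maximum matching follows Kavitha \cite{Kav}. Integrality gaps of linear programs were turned into hardness for strict monotone constraint satisfaction problems in \cite{KMTV}.

\section{Algorithm}

Numbers $\kappa_v(e)\in[0,1]$, given for all $v$ and $e\in E(v)$, are called {\bf caps} if
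\begin{itemize}
\item[(K1)] $e\succeq_v f$ implies $\kappa_v(e)\ge\kappa_v(f)$, and
\item[(K2)] if $f=(u,w)$, $f\succ_u e'$ and $f\succ_w e''$, then $\kappa_u(e')+\kappa_w(e'')\le1$.
\end{itemize}

\begin{fact}\label{F:caps}
If $x$ is feasible, then the numbers $\gamma_v(e)$ are caps, and $\gamma_v(e)\ge x_e$.
\end{fact}
\begin{proof}
In (K2) we have $\gamma_u(e')+\gamma_w(e'')\le\beta_u(f)+\beta_w(f)\le1$. The rest is immediate.
\end{proof}

In the algorithm a man and a woman who get matched also divide one unit of money. Each of them cares first about money, but only up to the cap of the edge. We use a finite set $B\subseteq[0,1]$ that contains $0$, $1$ and, for every edge $e=(u,w)$, the numbers $\kappa_u(e)$ and $1-\kappa_w(e)$. An open interval between consecutive points of $B$ is a {\bf gap}.

\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
Algorithm {\em GS with Caps} $(G,\kappa,B,d)$
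\begin{enumerate}
\item Let $T$ consist of $B$ and of $d$ equally spaced points inside every gap.
\item Replace every edge $e=(u,w)$ by parallel {\bf contracts} $(e,t)$, one for each $t\in T$.

The {\bf gain} from $(e,t)$ is $\min\{t,\kappa_u(e)\}$ for $u$ and $\min\{1-t,\kappa_w(e)\}$ for $w$.
\item Every person ranks contracts by gain (larger is better), then by the original preference between their edges, and then arbitrarily but strictly.
\item Compute a stable matching $M^*$ of contracts by the Gale--Shapley algorithm.
\item Return the set $M$ of edges underlying $M^*$.
\end{enumerate}
Algorithm {\em LP Rounding} $(G)$

\smallskip
Compute an optimal solution $x$ of (\ref{LP}). Run {\em GS with Caps} with $\kappa=\gamma$, the smallest admissible set $B$, and $d=n$.
\end{minipage}}

\medskip
The Gale--Shapley algorithm works unchanged with parallel edges, in time linear in their number. In LP Rounding there are $O(m^2n)$ contracts, so the running time is polynomial.

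As an example take the following lists, where brackets mark a tie.
\[
u_1:\ (w_1,w_2)\qquad u_2:\ w_1\qquad\qquad w_1:\ u_1,\ u_2\qquad w_2:\ u_1
\]
The edge $(u_1,w_1)$ alone is a stable matching. The optimal $x$ is the perfect matching, and all caps equal $1$. Suppose that $u_1$ and $w_1$ sign a contract with parameter $t$. If $t<1$, then $u_1$ leaves for $w_2$, who offers him the whole unit. If $t>0$, then $w_1$ leaves for $u_2$ for the same reason. So the algorithm returns the perfect matching.

\begin{lemma}\label{L:stable}
The matching $M$ returned by GS with Caps is stable.
\end{lemma}
\begin{proof}
Suppose that $f=(u,w)$ blocks $M$. Let $t=\kappa_u(e')$ if $u$ is matched by an edge $e'$, and $t=0$ if he is single. By (K1) his gain from $(f,t)$ is $t$, which is at least his present gain if he is matched. As $f$ is strictly better for him, he prefers $(f,t)$ to his situation in $M^*$. If $w$ is matched by $e''$, then $1-t\ge\kappa_w(e'')$ by (K2) and $\kappa_w(f)\ge\kappa_w(e'')$ by (K1). So her gain from $(f,t)$ is at least her present gain, and she too prefers $(f,t)$. The same is true if she is single. Hence $(f,t)$ blocks $M^*$, a contradiction.
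\end{proof}

Given caps $\kappa$ and numbers $s_v\in[0,1]$, we call an edge $e\in E(v)$ {\bf low} at $v$ if $\kappa_v(e)\le s_v$, and {\bf high} at $v$ otherwise. By (K1), high edges are strictly better than low ones. A {\bf certificate of size $k$} consists of numbers $s_v\in[0,1]$ and of $k$ disjoint {\bf couples}, each made of a man and a woman, such that
\begin{itemize}
\item[(C1)] $s_u+s_w=1$ for every couple $u,w$, and $s_v=0$ if $v$ is in no couple;
\item[(C2)] $s_u+s_w\ge1$ for every edge $(u,w)$ that is high at both ends.
\end{itemize}
Couples need not be edges, and we may add isolated people to the instance in order to form them. If $(u,w)$ is high at both ends, then $s_u,s_w<1$. So by (C2) we have $s_u,s_w>0$, and both $u$ and $w$ belong to couples.

\begin{lemma}\label{L:cert}
If GS with Caps returns $M$, then there is a certificate of size at most $|M|+\lfloor |M|/d\rfloor$.
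\end{lemma}
\begin{proof}
Let $t_v$ be the parameter of the contract of $v$ in $M^*$. Put $t_v=0$ for a single man and $t_v=1$ for a single woman. In every gap choose a point of $T$ that is used by the fewest contracts of $M^*$. At most $|M|/d$ contracts use chosen points, and we call their ends {\em exceptional}. For $t\in B$ let $\bar t=t$. For any other $t\in T$ that is not chosen, let $\bar t$ be the end of its gap that lies on the same side of the chosen point as $t$. The map $t\mapsto\bar t$ is nondecreasing. It agrees on any two consecutive points of $T$ neither of which is chosen.

Every exceptional person gets $s_v=1$ and is coupled with a new isolated person, who gets $0$. The other pairs of $M$ are couples. For all people of $G$ who are not exceptional put $s_u=\bar t_u$ (men) and $s_w=1-\bar t_w$ (women). Then (C1) holds and the size is as claimed.

Let $f=(u,w)$ be high at both ends. Neither end is exceptional. Since $\kappa_u(f)$ and $1-\kappa_w(f)$ lie in $B$, we have $t_u<\kappa_u(f)$ and $1-t_w<\kappa_w(f)$. If some $t\in T$ satisfied $t_u<t<t_w$, then $(f,t)$ would give $u$ a gain above $t_u$ and $w$ a gain above $1-t_w$, so it would block $M^*$. Therefore $t_w\le t_u$ or $t_w$ is the successor of $t_u$ in $T$. In both cases $\bar t_w\le\bar t_u$, which is (C2).
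\end{proof}

A {\bf certified solution} is a feasible $x$, positive on all edges, together with a certificate for the caps $\gamma$. These caps are positive by Fact~\ref{F:caps}. Deleting edges with $x_e=0$ does not change $\beta$ and $\gamma$ on the other edges and does not lengthen ties. Since $|M|<n$, Lemma~\ref{L:cert} gives the following.

\begin{fact}\label{F:out}
If LP Rounding returns $M$ on an $(a,b)$-instance $G$, then some $(a,b)$-instance has a rational certified solution of value $\lp(G)$ and size at most $|M|$.
\end{fact}

\section{Approximation ratio}\label{S:ratio}

A certificate of size $k$ need not bound $\opt(G)$. We now join many copies of $G$ so that it does bound the optimum per copy.

Let $G$ have positive caps and a certificate of size $k$. A person is {\bf active} if some edge is low at him or her. Such a person has $s_v>0$ and so belongs to a couple. An active man $u$ and an active woman $w$ form a {\bf critical pair} if $s_u+s_w\le1$. Suppose that we are given a finite set $Z$ and, for every critical pair, a digraph $D_{uw}$ on $Z$, with loops allowed. A digraph on $Z$ is {\bf $\delta$-dense} if every set of at least $\delta|Z|$ vertices contains both ends of one of its arcs.

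For an integer $K\ge1$ and $\delta>0$ let $N=\lceil1/\delta\rceil$ and $Y=Z\times[N]^K$, where $[N]=\{1,\dots,N\}$. The instance $H$ is defined as follows.
\begin{itemize}
\item For every $y\in Y$ it contains a copy of $G$, called {\bf block} $y$, with people $(v,y)$. The edges of the blocks are {\bf internal}.
\item Let $u,w$ be a critical pair, let $(z,z')$ be an arc of $D_{uw}$, and let $i,i'\in[N]^K$ differ in coordinate $j$ and nowhere else. Then the copy of $u$ in block $(z,i)$ is joined to the copy of $w$ in block $(z',i')$ by an {\bf external} edge of {\bf level} $j$.
\item A person lists first the high internal edges, then the external edges, and then the low internal edges. Internal edges are ranked as in $G$. External edges are ranked strictly. Men prefer smaller levels, women prefer larger levels, and the order within a level is arbitrary.
\end{itemize}
The graph $H$ is simple, and all new ties have length $1$. So if $G$ is an $(a,b)$-instance, then so is $H$.

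\begin{lemma}\label{L:sound}
For every $\eta>0$ there are $K$ and $\delta$, depending only on $n$, $k$ and $\eta$, such that $\opt(H)\le(k+\eta)|Y|$ whenever all the digraphs $D_{uw}$ are $\delta$-dense.
\end{lemma}
\begin{proof}
Choose $K\ge 2k/\eta$, and then $\delta$ with $2\delta n(K+2)^n\le\eta/2$.

First let $S\subseteq Y$ with $|S|>2\delta|Y|$, let $u,w$ be a critical pair and let $j\in[K]$. We claim that an external edge of level $j$ joins $(u,y)$ to $(w,y')$ for some $y,y'\in S$. Consider the elements $(z,i')\in S$ for which there is no $(z',i')\in S$ with $(z,z')\in D_{uw}$. For fixed $i'$ their first coordinates span no arc, so there are at most $\delta|Y|$ such elements in all. Also, at most $|Y|/N\le\delta|Y|$ elements $(z,i')\in S$ have no $(z,i)\in S$ with $i$ differing from $i'$ exactly in coordinate $j$. Some $(z,i')\in S$ is of neither kind. The corresponding $y=(z,i)$ and $y'=(z',i')$ prove the claim.

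Let $M'$ be a stable matching of $H$. For active $v$ define $\ell(v,y)\in\{0,\dots,K+1\}$ according to how $(v,y)$ is matched in $M'$:
\begin{center}
\begin{tabular}{l|c|c|c}
 & high internal edge & external edge of level $j$ & low internal edge, or single\\ \hline
man & $0$ & $j$ & $K+1$\\
woman & $K+1$ & $j$ & $0$
\end{tabular}
\end{center}
Call a block $y$ {\em typical} if more than $2\delta|Y|$ blocks have the same vector $\ell(\cdot,y)$. The other blocks contain at most $2\delta n(K+2)^n|Y|\le\eta|Y|/2$ people. For a typical $y$ and a critical pair $u,w$ we have
\begin{equation}\label{E:level}
\ell(u,y)\le\ell(w,y)+1 .
\end{equation}
Indeed, otherwise $j=\ell(w,y)+1$ lies in $[K]$ and $\ell(w,y)<j<\ell(u,y)$. The claim, applied to the blocks with the same vector as $y$, then gives an external edge of level $j$ that blocks $M'$.

For a typical $y$ let $F_y(t)$ be the largest $\ell(u,y)$ over active men $u$ with $s_u\le t$, or $0$ if there are none. Give $(u,y)$ the weight $F_y(s_u)$ if $u$ is a man in a couple, and give $(w,y)$ the weight $K+2-F_y(1-s_w)$ if $w$ is a woman in a couple. All other people get weight $0$. The weights are nonnegative, and by (C1) they sum to $(K+2)k$ in each typical block. An active man has weight at least $\ell(u,y)$. By (\ref{E:level}), an active woman has weight at least $K+1-\ell(w,y)$.

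Take an edge of $M'$ with both ends in typical blocks. Its ends have total weight at least $K+1$, as we now check. If it is external of level $j$, they have at least $j$ and $K+1-j$. If it is internal and low at some end, that end alone has at least $K+1$. If it is internal and high at both ends, then both ends are in couples and $s_u\ge1-s_w$. As $F_y$ is nondecreasing, the total is then at least $K+2$. Hence
\[
|M'|\le\frac{K+2}{K+1}\,k|Y|+\frac\eta2|Y|\le(k+\eta)|Y|.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:gap}
A certified solution $x$ of size $k$ in an $(a,b)$-instance satisfies $|x|\le\rho(a,b)\,k$.
\end{lemma}
\begin{proof}
Let $Z$ be a single point and let every $D_{uw}$ be a loop. These digraphs are $\delta$-dense for all $\delta>0$. Copy $x$ into every block of $H$ and give mass $0$ to external edges. The constraints of people and of internal edges are unchanged. If $f$ is an external edge at a copy of $v$, and $e$ is a best low edge of $v$, then the value of $\beta$ for $f$ at this end is $\gamma_v(e)\le s_v$. External edges join critical pairs, so their constraints hold too. Therefore
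\[
|x||Y|\le\lp(H)\le\rho(a,b)\,\opt(H)\le\rho(a,b)(k+\eta)|Y|
\]
by Lemma~\ref{L:sound}, and $\eta$ is arbitrary.
\end{proof}

Lemma~\ref{L:stable}, Fact~\ref{F:out} and Lemma~\ref{L:gap} give our first theorem.

\begin{theorem}\label{T:alg}
LP Rounding runs in polynomial time. On every $(a,b)$-instance $G$ it returns a stable matching $M$ with $\opt(G)\le\lp(G)\le\rho(a,b)|M|$.
\end{theorem}

\section{Hardness of approximation}

The instance $H$ above has a large fractional solution. We now choose $G$ and $Z$ so that it has a large integral solution when a given unique game is almost satisfiable. The first fact is essentially due to Gale and Sotomayor \cite{GSo}.

\begin{fact}\label{F:mono}
If $G'$ is obtained from $G$ by deleting people, then $\opt(G')\le\opt(G)$.
\end{fact}
\begin{proof}
Let $M'$ be stable in $G'$. Break the ties of $G$ so that every edge of $M'$ comes first in its two ties. Then $M'$ remains stable in $G'$. Let $M$ be stable in $G$ for these strict lists, and hence also for the original ones. If $|M|<|M'|$, then $M\oplus M'$ has a path component $v_0,\dots,v_{2r+1}$ whose first and last edges are in $M'$. This path lies in $G'$, and its ends are single in $M$. So $v_0$ prefers $M'$. Stability of $M$ makes $v_1$ prefer $M$, stability of $M'$ then makes $v_2$ prefer $M'$, and so on. Finally $v_{2r+1}$ prefers $M$, in which this person is single, a contradiction.
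\end{proof}

Let $S_q$ be the set of permutations of $[q]$. A {\bf lift} of $G$ has people $(v,g)$ for all people $v$ of $G$ and all $g\in S_q$. For every edge $e=(u,w)$ it has the edges joining $(u,g)$ to $(w,\sigma_e\circ g)$, $g\in S_q$, where $\sigma_e\in S_q$ is fixed. Thus $(v,g)$ meets exactly one copy of each edge of $E(v)$, and we let it rank these copies as $v$ ranks the originals. Lengths of ties are preserved.

\begin{lemma}\label{L:lift}
Let $x$ be feasible and let all numbers $qx_e$ be integers. Then some lift $\hat G$ has stable matchings $M_1,\dots,M_q$, each of size $q!\,|x|$, such that every copy of an edge $e$ belongs to exactly $qx_e$ of them.
\end{lemma}
\begin{proof}
For every $v$ choose disjoint sets $P_{v,e}\subseteq[q]$ of size $qx_e$, for $e\in E(v)$. Let $Q_{v,e}=[q]\setminus\bigcup_{f\succeq_v e}P_{v,f}$, a set of size $q\beta_v(e)$. By (\ref{LP}), for $e=(u,w)$ we can choose $\sigma_e$ that maps $P_{u,e}$ onto $P_{w,e}$ and maps $Q_{u,e}$ into the complement of $P_{w,e}\cup Q_{w,e}$. Put the copy of $e$ at $(v,g)$ into $M_j$ if and only if $g(j)\in P_{v,e}$. This rule gives the same answer at both ends of the copy. So $M_j$ is a matching, and both counts are as claimed. A blocking copy of $e$ at $(u,g)$ would require $g(j)\in Q_{u,e}$ and $\sigma_e(g(j))\in Q_{w,e}$, which is impossible.
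\end{proof}

The next lemma is a standard long code reduction in the style of \cite{DMR,BK}. It uses two published results.

The first concerns unique games. A unique game is a bipartite multigraph with sides $V,V'$ and a bijection $p_e:[R]\to[R]$ for every edge $e=(v,t)$, where $v\in V$ and $t\in V'$. A labeling $L:V\cup V'\to[R]$ satisfies $e$ if $p_e(L(v))=L(t)$. Khot and Regev \cite[Section 3]{KR} derive the following from the UGC. For every $\zeta>0$ there is $R$ such that, for games in which all vertices of $V$ have the same degree, it is NP-hard to distinguish these two cases:
\begin{itemize}
\item some labeling satisfies all edges at a $1-\zeta$ fraction of the vertices of $V$;
\item no labeling satisfies more than a $\zeta$ fraction of the edges.
\end{itemize}

The second concerns a finite set $\Omega$ with the uniform measure. For $f:\Omega^R\to[0,1]$ let $I_r^{\le d}(f)$ be the usual influence of coordinate $r$ on the part of $f$ of degree at most $d$. These influences sum to at most $d$, and they do not change if one permutation of $\Omega$ is applied to all coordinates. Let $\mathcal T$ be a symmetric, irreducible and aperiodic Markov operator on $\Omega$, and let $\mu>0$. By a theorem of Dinur, Mossel and Regev \cite[Theorem 3.1]{DMR}, there are $\tau>0$ and $d$, independent of $R$, with the following property. If $f,f':\Omega^R\to[0,1]$ have means at least $\mu$ and $\langle f,\mathcal T^{\otimes R}f'\rangle=0$, then some $r$ satisfies both $I_r^{\le d}(f)\ge\tau$ and $I_r^{\le d}(f')\ge\tau$.

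\begin{lemma}\label{L:ug}
Assume the UGC and fix $q\ge2$ and $\delta>0$. Given a set $Z$ and digraphs $D_\pi$ on $Z$, for $\pi\in S_q$, it is NP-hard to distinguish the following cases.
\begin{itemize}
\item[\rm Yes:] There are $Z_0\subseteq Z$ with $|Z_0|\ge(1-\frac2q)|Z|$ and $\omega:Z_0\to[q]$ such that $\omega(z')=\pi(\omega(z))$ for every $\pi$ and every arc $(z,z')\in D_\pi$ with $z,z'\in Z_0$.
\item[\rm No:] Every $D_\pi$ is $\delta$-dense.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Omega=[q]\cup\{*\}$. Put $\mathcal T(\alpha,\alpha')=\frac1{q+1}$ if $\alpha=*$ or $\alpha'=*$, put $\mathcal T(\alpha,\alpha)=\frac q{q+1}$ for $\alpha\in[q]$, and let the other entries be $0$. Take $\tau$ and $d$ for this operator and $\mu=\delta/2$. Start from a unique game with $\zeta<\min\{1/q,\ \mu\tau^2/d^2\}$.

Let $Z=V\times\Omega^R$. For $\xi\in\Omega^R$ and an edge $e$ define $\xi^e$ by $\xi^e_{p_e(r)}=\xi_r$. The digraph $D_\pi$ has an arc from $(v,\xi)$ to $(v',\chi)$ if there are edges $e=(v,t)$ and $e'=(v',t)$, possibly equal, such that for every $r$
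\[
\xi^e_r=*\quad\text{or}\quad\chi^{e'}_r=*\quad\text{or}\quad\chi^{e'}_r=\pi(\xi^e_r).
\]

Suppose that $L$ satisfies all edges at the vertices of $V_0\subseteq V$, where $|V_0|\ge(1-\zeta)|V|$. Let $Z_0$ consist of all $(v,\xi)$ with $v\in V_0$ and $\xi_{L(v)}\ne*$, and put $\omega(v,\xi)=\xi_{L(v)}$. The condition for $r=L(t)$ shows that we are in the Yes case.

Suppose now that $S\subseteq Z$ has at least $\delta|Z|$ elements and spans no arc of some $D_\pi$. Let $f_v(\xi)=1$ if $(v,\xi)\in S$ and $f_v(\xi)=0$ otherwise. Call $v$ {\em heavy} if $f_v$ has mean at least $\mu$. At least a $\mu$ fraction of $V$ is heavy. The set $\Lambda_v=\{r:I_r^{\le d}(f_v)\ge\tau\}$ has at most $d/\tau$ elements. Take edges $e=(v,t)$ and $e'=(v',t)$ with $v,v'$ heavy. Define $f$ and $f'$ by $f(\xi^e)=f_v(\xi)$ and $f'(\pi^{-1}\chi^{e'})=f_{v'}(\chi)$, where $\pi^{-1}$ acts on every coordinate and fixes $*$. As $S$ spans no arc, $\langle f,\mathcal T^{\otimes R}f'\rangle=0$. Hence $p_e(\Lambda_v)$ meets $p_{e'}(\Lambda_{v'})$.

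Label every heavy $v$ by a random element of $\Lambda_v$. For every $t$ with a heavy neighbor fix an edge $e'=(v',t)$ with $v'$ heavy, and label $t$ by an independent random element of $p_{e'}(\Lambda_{v'})$. Every edge at a heavy vertex is satisfied with probability at least $\tau^2/d^2$. So some labeling satisfies more than a $\zeta$ fraction of all edges.
\end{proof}

\begin{theorem}\label{T:hard}
Assume the UGC. For all $a,b\in\{1,2,\dots,\infty\}$ and $\eps>0$ it is NP-hard to approximate the size of a largest stable matching in $(a,b)$-instances within the factor $\rho(a,b)-\eps$.
\end{theorem}
\begin{proof}
Apply Fact~\ref{F:out} to an instance with $\lp/\opt>\rho(a,b)-\eps$. This gives a fixed $(a,b)$-instance $G$ with a rational certified solution $x$ of size $k$ such that $|x|/k>\rho(a,b)-\eps$. Choose a common denominator $q\ge2$ of $x$ and a number $\eta>0$ with
\[
\Big(1-\frac2q\Big)\frac{q!\,|x|}{q!\,k+\eta}>\rho(a,b)-\eps .
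\]
Take $\hat G$ and $M_1,\dots,M_q$ from Lemma~\ref{L:lift}. Copy the caps and the numbers $s_v$ to $\hat G$, and couple $(u,g)$ with $(w,g)$ whenever $u,w$ is a couple of $G$. This is a certificate of size $q!\,k$. Take $K$ and $\delta$ from Lemma~\ref{L:sound} for $\hat G$ and $\eta$. Everything so far has constant size.

For an active person $\hat v=(v,g)$ let $A_{\hat v}$ be the set of those $j\in[q]$ for which $\hat v$ is not matched in $M_j$ by an edge that is high at $\hat v$. If $e$ is a best low edge of $v$, then $|A_{\hat v}|=q\gamma_v(e)\le qs_v$. So for every critical pair $\hat u,\hat w$ we can fix $\pi\in S_q$ with $\pi(A_{\hat u})\cap A_{\hat w}=\emptyset$. Given an input of Lemma~\ref{L:ug}, let $D_{\hat u\hat w}=D_\pi$ for this $\pi$, and build $H$ from $\hat G$. It is an $(a,b)$-instance of polynomial size.

In the No case $\opt(H)\le(q!\,k+\eta)|Y|$ by Lemma~\ref{L:sound}. In the Yes case keep only the blocks $(z,i)$ with $z\in Z_0$, and use the matching $M_{\omega(z)}$ in block $(z,i)$. No internal edge blocks the union of these matchings. Consider an external edge from $\hat u$ in block $(z,i)$ to $\hat w$ in block $(z',i')$. We have $\omega(z')=\pi(\omega(z))$, so $\omega(z)\notin A_{\hat u}$ or $\omega(z')\notin A_{\hat w}$. Thus one of its ends is matched by a high edge, which it prefers to all external edges. The union is therefore stable in the remaining instance, and Fact~\ref{F:mono} gives $\opt(H)\ge(1-\frac2q)\,q!\,|x||Y|$.
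\end{proof}

\section{Values of the ratio}

The function $\rho$ is symmetric and nondecreasing, and its values at $\infty$ are the suprema of its values at finite arguments. We may therefore assume that $a\le b$. We begin with the lower bounds. The instances $K(a,a)$ and $S(b,b)$ below are modelled on the gap examples of \cite{IMY}. The {\bf slack} of $v$ is $1-x(E(v))$.

\begin{fact}\label{F:low}
Let $x$ be feasible and positive in an $(a,b)$-instance with $k$ men and $k$ women. Suppose that for some $\theta\in[0,1]$ all men have slack at most $\theta$ and all women have slack at most $1-\theta$. Then $\rho(a,b)\ge2-|x|/k$.
\end{fact}
\begin{proof}
Couple the men with the women arbitrarily, and give $s_v=\theta$ to men and $s_v=1-\theta$ to women. For every $v$ with positive slack add a new neighbor, who gets $0$ and is adjacent only to $v$. The new edge is strictly last for $v$, and its mass is the slack of $v$. It satisfies (\ref{LP}) and is low at $v$. We obtain a certified solution of size $k$ and value $2k-|x|$, so Lemma~\ref{L:gap} applies.
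\end{proof}

We apply Fact~\ref{F:low} to disjoint unions of two kinds of instances.

The instance $K(i,j)$ is the complete bipartite graph on $i$ men and $j$ women, with every list a single tie and with $x_e=\frac1{i+j-1}$. Men have slack $\frac{i-1}{i+j-1}$ and women have slack $\frac{j-1}{i+j-1}$, so $x$ is feasible.

The instance $S(b,j)$ is the complete bipartite graph on $b\ge2$ men and women $w_1,\dots,w_j$. Every man ranks the women strictly in this order, and every woman is indifferent between all men. With $r=1-\frac1b$, each edge at $w_i$ has mass $r^{i-1}/b$. For such an edge $\beta_u=r^i$ and $\beta_w=1-r^{i-1}$, so $x$ is feasible. Men have slack $r^j$, and $w_i$ has slack $1-r^{i-1}$.

\begin{itemize}
\item $K(a,a)$ with $\theta=\frac12$ gives $\rho(a,a)\ge2-\frac a{2a-1}=\frac32-\frac1{4a-2}$.
\item $S(b,b)$ with $\theta=r^b$ gives $\rho(1,b)\ge1+r^b$.
\item For $a\ge2$ the union of $K(a+1,a)$ and $K(a-1,a)$ has $k=2a$ and $|x|=a+\frac12$. With $\theta=\frac12$ it gives $\rho(a,a+1)\ge\frac32-\frac1{4a}$.
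\item Let $j$ be the least integer with $r^j\le\frac12$. The union of $S(b,j)$ and $b-j$ copies of $K(1,2)$ has $k=2b-j$ and $|x|=b(1-r^j)+b-j$, and we can take $\theta=\frac12$. As $b\to\infty$ we have $r^j\to\frac12$ and $j/b\to\ln2$. This gives $\rho(2,\infty)\ge1+\frac1{4-2\ln2}$.
\end{itemize}

\medskip\noindent{\bf The charging scheme}
For the upper bounds we distribute the value of a certified solution among the couples. If no couple is charged more than $1+p$, then $\rho(a,b)\le1+p$ by Fact~\ref{F:out}. Both members of a couple $u,w$ are said to have {\bf class} $\theta=s_u=1-s_w$. We use nonnegative functions $\varphi$ and $\psi$ with
\begin{equation}\label{E:split}
\varphi(x,\beta,\theta)+\psi(x,\beta',\theta')\ge x\qquad\text{whenever }\ \beta+\beta'+x\le1\ \text{ and }\ 0<\theta'\le\theta<1,
\end{equation}
where $x>0$ and $\beta,\beta'\ge0$. An edge that is low at some end is charged in full to one such end. If $e=(u,w)$ is high at both ends, and these have classes $\theta$ and $\theta'$, then $u$ is charged $\varphi(x_e,\beta_u(e),\theta)$ and $w$ is charged $\psi(x_e,\beta_w(e),\theta')$. By (\ref{LP}), (C2) and (\ref{E:split}) the total charge is at least $|x|$.

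A person with $s_v=0$ is charged nothing, and one with $s_v=1$ is charged at most $1$. So it suffices to consider a member $v$ of a couple of class $0<\theta<1$. The high ties of $v$ occupy intervals $(t_i,t_{i-1}]$, where $1=t_0>t_1>\dots>t_h\ge0$, and the low edges have mass at most $t_h$. If $t_h>s_v$, then $v$ has no low edges, and we append a fictitious high tie with one edge of mass $t_h-s_v$. In every case we then have
\[
h\ge1,\qquad t_{h-1}>s_v\ge t_h ,
\]
and the charge of $v$ is at most $t_h$ plus the sum of $\varphi$ (or $\psi$) over all high edges of $v$. Edges of the $i$-th tie have $\beta_v(e)=t_i$.

\begin{lemma}\label{L:aa}
$\rho(a,a)\le1+p$ for $p=\frac{a-1}{2a-1}$.
\end{lemma}
\begin{proof}
Charge each end $v$ the amount $\max\{0,\ px_e+\frac{s_v-\beta_v(e)}{2a-1}\}$, where $s_v$ is $\theta$ for the man and $1-\theta'$ for the woman. The two amounts add up to at least $(2p+\frac1{2a-1})x_e=x_e$, which is (\ref{E:split}). An edge before the $h$-th tie costs at most $px_e$, and the $h$-th tie has at most $a$ edges. As $\frac a{2a-1}=1-p$, the charge of $v$ is at most
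\[
t_h+p(1-t_h)+(1-p)(s_v-t_h)=p+(1-p)s_v .
\]
For a couple these bounds add up to $1+p$.
\end{proof}

\begin{lemma}\label{L:1b}
$\rho(1,b)\le1+r^b$ for $2\le b<\infty$ and $r=1-\frac1b$.
\end{lemma}
\begin{proof}
Let $\Phi_\theta(t)=\min_{i\ge0}(r^it+i\theta/b)$, the minimum being over integers. This function equals $t$ on $[0,\theta]$ and has slope $r^i$ on $[\theta r^{1-i},\theta r^{-i}]$ for $i\ge1$. Its slope is thus nonincreasing in $t$ and nondecreasing in $\theta$. Put
\[
\varphi(x,\beta,\theta)=\Phi_\theta(\beta+x)-\Phi_\theta(\beta),\qquad
\psi(x,\beta,\theta)=x-\Phi_\theta(1-\beta)+\Phi_\theta(1-\beta-x).
\]
Both functions are nonnegative, and the two monotonicity properties of the slope give (\ref{E:split}).

The ties of a man are single edges, so his sum telescopes. He is charged at most $t_h+\Phi_\theta(1)-\Phi_\theta(t_h)=\Phi_\theta(1)\le r^b+\theta$.

For a woman let $c=1-t_h\ge\theta$. Before the $h$-th tie we have $1-\beta<\theta$, so $\psi=0$. The $h$-th tie has at most $b$ edges, of total mass at most $c$. On it $\psi$ is a concave nondecreasing function of $x$ that vanishes at $0$. So this tie costs at most $b\,\psi(c/b,t_h,\theta)=c-b(\Phi_\theta(c)-\Phi_\theta(rc))$. Since $c\ge\theta$, the minimum defining $\Phi_\theta(c)$ is attained at some $i\ge1$, and therefore $\Phi_\theta(c)=\Phi_\theta(rc)+\theta/b$. She is charged at most $t_h+c-\theta=1-\theta$.
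\end{proof}

\begin{lemma}\label{L:ainf}
$\rho(2,\infty)\le1+\frac1{4-2\ln2}$, and $\rho(a,\infty)\le\frac32-\frac1{4a}$ for $3\le a<\infty$.
\end{lemma}
\begin{proof}
Let $\lambda=\lambda(\theta)\in[0,1]$ be a nondecreasing function, to be chosen below. Put
\[
\varphi(x,\beta,\theta)=\lambda x\min\Big\{1,\frac\theta{\beta+x}\Big\},\qquad
\psi(x,\beta,\theta)=x-\lambda x\min\Big\{1,\frac\theta{1-\beta}\Big\}.
\]
Then (\ref{E:split}) holds. The high edges of a woman have total mass $c=1-t_h\ge\theta$, and each of them has $\psi\le x(1-\lambda\theta/c)$. So she is charged at most $1-\lambda\theta$.

A tie of a man that occupies $(\beta,\gamma]$ has at most $a$ edges. Since $x/(\beta+x)$ is concave in $x$, this tie costs at most $\lambda\Delta(\gamma,\beta)$, where
\[
\Delta(\gamma,\beta)=\min\{\gamma-\beta,\ \theta g(\beta/\gamma)\},\qquad g(r)=\frac{a(1-r)}{1+(a-1)r}.
\]
From now on let $\gamma=t_{h-1}$ and $\beta=t_h$, so that $0\le\beta\le\theta<\gamma\le1$. The couple is charged at most $1+C$, where
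\[
C=\beta+\lambda\theta\sum_{i=1}^{h-1}g(t_i/t_{i-1})+\lambda\Delta(\gamma,\beta)-\lambda\theta .
\]

\smallskip\noindent{\em Case $a=2$.} Take the constant $\lambda=1/(2-\ln2)$. We have $g(r)\le\ln(1/r)$ on $(0,1]$, so the sum in $C$ is at most $\ln(1/\gamma)$. We claim that
\[
\Delta(\gamma,\beta)\le\theta\ln(\gamma/\theta)+(\theta-\beta)/\lambda\qquad\text{for all }0\le\beta\le\theta\le\gamma .
\]
The claim is homogeneous, so let $\theta=1$. For $\gamma\in[1,2-\beta]$ the function $\Delta-\ln\gamma$ equals $\gamma-\beta-\ln\gamma$ and is nondecreasing. For larger $\gamma$ its derivative is $\frac{4\beta}{(\gamma+\beta)^2}-\frac1\gamma\le0$. Its maximum is thus $2(1-\beta)-\ln(2-\beta)$. This is at most $(2-\ln2)(1-\beta)$ by concavity of the logarithm, which proves the claim. Hence
\[
C\le\theta+\lambda\theta\big(\ln(1/\theta)-1\big)=\lambda\theta\big(1-\ln(2\theta)\big)\le\lambda/2 .
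\]

\smallskip\noindent{\em Case $a\ge3$.} Let $p=\frac{2a-1}{4a}\ge\frac5{12}$. For $\theta\le p$ take $\lambda=0$, so that $C=\beta\le p$. For $\theta>p$ take $\lambda=(1+(a-1)\theta)/a$. Then $\lambda g(\theta)=1-\theta$ and $1-\lambda=\frac{a-1}a(1-\theta)$. The function $g$ is convex, and direct calculation gives
\[
g(rr')-g(r)-g(r')=\frac{a(1-r)(1-r')\big((a-1)^2rr'-1\big)}{(1+(a-1)r)(1+(a-1)r')(1+(a-1)rr')}.
\]
So $g(r)+g(r')\le g(rr')$ whenever $r,r'\le1$ and $rr'\ge\frac14$. As $\gamma>\theta>\frac14$, the sum in $C$ is at most $g(\gamma)$, and also $g(\gamma)+g(\theta/\gamma)\le g(\theta)$. We claim that
\begin{equation}\label{E:claim}
\beta+\lambda\theta g(\gamma)+\lambda\Delta(\gamma,\beta)\le\theta+\theta(1-\theta).
\end{equation}
The two terms in the minimum defining $\Delta$ are equal at $\beta_0=\frac{a\theta-\gamma}{a-1}\in(0,\theta]$. On $[0,\beta_0]$ we bound $\Delta$ by the first term, and the resulting left side is nondecreasing in $\beta$. On $[\beta_0,\theta]$ we bound $\Delta$ by the second term, and the resulting left side is convex in $\beta$. It remains to check the points $\theta$ and $\beta_0$. At $\beta=\theta$ we get $\theta+\lambda\theta(g(\gamma)+g(\theta/\gamma))\le\theta+\lambda\theta g(\theta)$, which is the right side of (\ref{E:claim}). At $\beta=\beta_0$ we get $\beta_0+\lambda\theta g(\gamma)+\lambda(\gamma-\beta_0)$. This is a convex function of $\gamma\in[\theta,1]$, and it equals $\theta+\theta(1-\theta)$ both at $\gamma=\theta$ and at $\gamma=1$. So (\ref{E:claim}) holds, and
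\[
C\le\theta(1-\theta)+\theta(1-\lambda)=\frac{2a-1}a\,\theta(1-\theta)\le p.\qedhere
\]
\end{proof}

Together with the lower bounds, Lemmas \ref{L:aa}--\ref{L:ainf} give the following.

\begin{theorem}\label{T:val}
For finite $a$ and $b$ we have $\rho(a,a)=\frac32-\frac1{4a-2}$ and $\rho(1,b)=1+(1-\frac1b)^b$. In the limit, $\rho(\infty,\infty)=\frac32$ and $\rho(1,\infty)=1+\frac1e$. Moreover,
\[
\rho(a,b)=\frac32-\frac1{4a}\quad(3\le a<b\le\infty),\qquad
\frac{11}8\le\rho(2,b)\le\rho(2,\infty)=1+\frac1{4-2\ln2}\quad(b\ge3).
\]
\end{theorem}

\section{Extension to nearly linear time}

The linear program does not have to be solved exactly. Call $x\ge0$ {\bf $\eps$-feasible} if $x(E(v))\le1$ for all $v$ and $\beta_u(e)+\beta_w(e)+x_e\le1+\eps$ for all $e=(u,w)$. In this section $\eps$ is rational and $0<\eps<1$.

\begin{lemma}\label{L:repair}
If $x$ is rational and $\eps$-feasible in $G$, then $\lp(G)\ge(1-\eps)|x|$.
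\end{lemma}
\begin{proof}
We modify the proof of Lemma~\ref{L:lift}, taking $q$ so that $\eps q$ is an integer too. For a man $u$ order $[q]$ by listing first the elements that lie in no $P_{u,e}$, and then the sets $P_{u,e}$ from the worst edge to the best. Let $X_u$ consist of the first $\eps q$ elements. Every $Q_{u,e}$ is an initial segment, so $|Q_{u,e}\setminus X_u|=q\max\{0,\beta_u(e)-\eps\}\le q(1-x_e-\beta_w(e))$. We can thus choose $\sigma_e$ that maps $P_{u,e}$ onto $P_{w,e}$ and maps $Q_{u,e}\setminus X_u$ into the complement of $P_{w,e}\cup Q_{w,e}$.

Now an edge at a man $(u,g)$ can block $M_1$ only if $g(1)\in X_u$. Delete all men with $g(1)\in X_u$, together with their partners in $M_1$. The rest of $M_1$ is stable in the remaining instance. At the copies of $u$ we lose $q!\max\{0,\eps-1+x(E(u))\}\le q!\,\eps\, x(E(u))$ edges. By Fact~\ref{F:mono}, the lift has a stable matching of size at least $(1-\eps)\,q!\,|x|$. Let $x'_e$ be the fraction of the copies of $e$ that it contains. Averaging the constraints (\ref{LP}) of the lift over all copies of a person or of an edge shows that $x'$ is feasible in $G$.
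\end{proof}

\begin{lemma}\label{L:young}
An $\eps$-feasible $x$ with $|x|\ge(1-\eps)\opt(G)$ can be found in time $m\cdot\mathrm{poly}(\log m,1/\eps)$.
\end{lemma}
\begin{proof}
We use Young's algorithm \cite[Theorem 1]{Young}. Given a feasible system $Cy\ge c$, $Py\le p$, $y\ge0$ with nonnegative coefficients, $\nu$ of them nonzero, it finds $y\ge0$ with $Cy\ge c$ and $Py\le(1+\eps')p$ in time $O(\nu\log\nu/\eps'^2)$.

For $e=(u,w)$ let $R_e=\{f:f\succeq_u e\}\cup\{f:f\succeq_w e\}$. Then $\beta_u(e)+\beta_w(e)+x_e=2-x(R_e)$. Write every list as a sequence and consider its dyadic intervals. Each $R_e$ consists of at most three contiguous pieces of lists, so it is a disjoint union of $O(\log m)$ dyadic intervals. Introduce two variables $y_I$ and $y'_I$ for every dyadic interval $I$. For an integer $k$ consider the system
\[
x(E(v))\le1,\qquad y_I+y'_I\le1,\qquad y'_I+x(I)\ge1,\qquad\sum_{I\text{ in }R_e}y_I\ge1,\qquad|x|\ge k ,
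\]
where the sum is over the chosen decomposition of $R_e$. It has $O(m\log m)$ nonzero coefficients. It is feasible for $k\le\opt(G)$, as we can take a largest stable matching with $y_I=x(I)$ and $y'_I=1-x(I)$. Binary search, in which a run fails if it gives no valid output within the time bound, therefore yields an approximate solution for some $k\ge\opt(G)$. In it $y_I\le x(I)+\eps'$, so $x(R_e)\ge1-O(\eps'\log m)$. Take $\eps'$ to be a small multiple of $\eps/\log m$ and divide $x$ by $1+\eps'$.
\end{proof}

\begin{theorem}\label{T:fast}
There is an algorithm that, given an $(a,b)$-instance $G$ and $\eps>0$, finds in time $m\cdot\mathrm{poly}(\log m,1/\eps)$ a stable matching $M$ with $\opt(G)\le(\rho(a,b)+\eps)|M|$.
\end{theorem}
\begin{proof}
It suffices to obtain the ratio $\rho(a,b)+O(\eps)$ when $d=1/\eps\ge5$ is an integer. Take $x$ from Lemma~\ref{L:young} and put
\[
\kappa_v(e)=\max\{\eps,\ \eps\lfloor\gamma_v(e)/\eps\rfloor-\eps\}.
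\]
These numbers lie in $[\eps,1-\eps]$ and satisfy (K1) and $\gamma_v(e)\le\kappa_v(e)+2\eps$. Condition (K2) is clear if one of the two caps is $\eps$. Otherwise their sum is at most $\beta_u(f)+\beta_w(f)-2\eps\le1$. Run GS with Caps with this $d$ and with $B$ the set of multiples of $\eps$ in $[0,1]$. There are $O(m/\eps^2)$ contracts, which gives the running time. The output $M$ is stable by Lemma~\ref{L:stable}, and by Lemma~\ref{L:cert} there is a certificate of size $k\le(1+\eps)|M|$.

Build $H$ and copy $x$ into its blocks as in the proof of Lemma~\ref{L:gap}. For an external edge, the value of $\beta$ at a copy of $v$ is now at most $s_v+2\eps$. So the copied vector is $4\eps$-feasible in $H$. Lemmas \ref{L:repair} and \ref{L:sound} give
\[
(1-4\eps)|x||Y|\le\lp(H)\le\rho(a,b)(k+\eta)|Y|
\]
for every $\eta>0$. Hence $(1-4\eps)(1-\eps)\,\opt(G)\le\rho(a,b)(1+\eps)|M|$.
\end{proof}

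\end{document}
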